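\documentclass{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\pr}{\mathrm{Pr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\title{A Polylogarithmic PRG for Gaussian Polynomial Threshold Functions of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A degree-$d$ polynomial threshold function (PTF) is the sign of a real polynomial of degree at most $d$. These functions are a standard object of study in complexity theory and learning theory. This paper is about producing, from few random bits, a vector that no such function can tell apart from a standard Gaussian $X$ in $\R^n$. That is, we want an efficiently computable pseudorandom generator (PRG) $\mathcal{G}:\{0,1\}^S\rightarrow\R^n$ such that
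$$
\left|\E[f(X)]-\E_{s\in_u\{0,1\}^S}[f(\mathcal{G}(s))]\right|\leq\epsilon
$$
for all degree-$d$ PTFs $f$, with the seed length $S$ as small as possible.

Kane \cite{Kane11} achieved $S=\log(n)2^{O_c(d)}\epsilon^{-4-c}$ for every $c>0$. We obtain a seed length that is polynomial in $d$ and in $\log(1/\epsilon)$. Our argument applies equally to any function of $r$ PTFs. Call a random vector a \emph{$k$-design} if its moments of order at most $k$ are those of a standard Gaussian. For example, a $k$-independent family of Gaussians is a $k$-design. Our main result is the following.

\begin{thm}\label{MainThm}
There is an absolute constant $C$ for which the following holds. Let $n,d,r$ be positive integers, let $0<\epsilon<1/2$, and let $L\geq Crd\log(2rd/\epsilon)$ be an integer. Set $\theta=L^{-500}$ and $\ell=L^{1002}$. Let $Y_1,\ldots,Y_{\ell+1}$ be independent $L^{25}$-designs in $\R^n$, and let
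$$
Z=\sin(\theta)\sum_{j=1}^{\ell}\cos(\theta)^{j-1}Y_j+\cos(\theta)^{\ell}Y_{\ell+1}.
$$
Then every function $f$ of $r$ degree-$d$ PTFs satisfies
$$
|\E[f(Z)]-\E[f(X)]|\leq\epsilon.
$$
\end{thm}

After discretizing and reducing the dimension, we get a generator in which the dependence on $n$ is separated from the dependence on $\epsilon$.

\begin{cor}\label{PRGCor}
There is a PRG, computable in time $\poly(n,r,d,\log(1/\epsilon))$, that $\epsilon$-fools all functions of $r$ degree-$d$ PTFs of Gaussians and has seed length
$$
O(d\log n)+\poly(r,d,\log(1/\epsilon)).
$$
\end{cor}

The first term is optimal up to a constant for $2\leq d\leq n^{0.99}$. Indeed, if a generator has fewer than $\binom{n+\lfloor d/2\rfloor}{n}$ outputs, then some nonzero $q$ of degree at most $d/2$ vanishes on all of them, and $\sgn(q^2)$ is not fooled.

Work since \cite{Kane11} has improved the dependence on $\epsilon$ and the dependence on $d$ separately. For fixed $d$, Kane reduced the seed length to $O_{c,d}(\log(n)\epsilon^{-2-c})$ in \cite{Kane12} and to $O_{c,d}(\log(n)\epsilon^{-c})$ in \cite{Kane14}. For growing $d$, O'Donnell, Servedio and Tan obtained $(d/\epsilon)^{O(\log d)}\log n$ and then, with Kane, $(d/\epsilon)^{O(1)}\log n$ \cite{OSTK}. Independently of the latter result, Kelley and Meka \cite{KM} obtained $d^{O(1)}\log(n/\epsilon)\log(1/\epsilon)\epsilon^{-2}$. Yao and Zhao \cite{YZ} fooled functions of $r$ PTFs with seed length $\poly(r,d,1/\epsilon)\log n$. Polylogarithmic dependence on $1/\epsilon$ was known for $d=1$ \cite{MZ,KoM,GKM} and for $d=2$ \cite{Kane15}. To our knowledge it was not known for $d=3$. We have not tried to make our exponents small, so the earlier generators remain preferable in some ranges, for instance when $\epsilon$ is not very small, or when $d\leq 2$ and $\epsilon$ is tiny. We prove nothing about the hypercube.

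The geometrically weighted sum in Theorem \ref{MainThm} is essentially the generator of \cite{Kane14}. We also take from that paper the reduction to a single step, in which $X$ is compared with $\cos(\theta)X+\sin(\theta)Y$ for a design $Y$. What is new is the analysis of this step. The arguments of \cite{Kane11,OSTK,KM} discard the points near which the polynomial is badly behaved. These points must have probability about $\epsilon$, which forces the steps to be polynomially small in $\epsilon$. The argument of \cite{Kane14} instead decomposes the polynomial into well-behaved pieces, but the number of pieces can be enormous. We do neither.

As in \cite{GKM,HKKLMT}, we work with characteristic functions. For a polynomial $P$, whose norm may be exponentially large, consider
$$
F(\theta)=\E\left[e^{iP(\cos(\theta)X+\sin(\theta)Y)}\right].
$$
Since $Y$ is a design, many derivatives of $F$ vanish at $0$. If we also knew that $F$ had almost no high frequencies near $0$, we could conclude that it is almost constant on a fairly long interval. To study the frequency $\xi$, we write $X$ as a combination of $m$ independent Gaussians. This turns the Fourier coefficient into the expectation of an $m$-dimensional oscillatory integral, where $m$ is only polylogarithmic.

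Three things then have to be shown. The first is that this integral is tiny if its phase is nowhere close to stationary in a small \emph{complex} ball. It is easy to push the contour to where the integrand is tiny, but we have no useful bound on the area of the new contour. We get around this using a curvature property of Hodge norms. The second is that the phase is very rarely close to stationary when $Y$ is replaced by a complex Gaussian. This comes from rotational symmetry and B\'ezout's inequality. The third is that the same holds when $Y$ is a design. For this we use the $L^2$ theorems of H\"ormander and Skoda to build a low-degree polynomial that is large at every bad value of $Y$ but has small second moment.

Section \ref{basicSec} collects standard facts and reduces the problem to characteristic functions. Sections \ref{torusSec}, \ref{stationarySec} and \ref{designSec} carry out the three steps just described. They are combined in Section \ref{mainSec} to prove Theorem \ref{MainThm}, and Corollary \ref{PRGCor} is derived in Section \ref{finiteSec}.

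\section{Definitions and Basic Properties}\label{basicSec}

The letters $X,X_j,G,G'$ always denote independent standard Gaussian vectors. ``Degree-$d$'' means degree at most $d$, where $d\geq1$. All implied constants are absolute, and ``large'' means larger than a suitable absolute constant. For complex vectors we write $a\cdot b=\sum a_jb_j$, without conjugation, and $|a|$ for the Hermitian norm. For matrices $|\cdot|$ is the Frobenius norm. We let $\Sph=\{z: z\cdot z=1\}$ be the complexified unit sphere, in whatever dimension is under discussion.

\begin{defn}
A \emph{function of $r$ degree-$d$ PTFs} is a function
$$
f(x)=h(\sgn(p_1(x)),\ldots,\sgn(p_r(x))),
$$
where the $p_j$ are real degree-$d$ polynomials and $h:\{-1,0,1\}^r\rightarrow[-1,1]$. A random vector $Z$ \emph{$\epsilon$-fools} $f$ if $|\E[f(Z)]-\E[f(X)]|\leq\epsilon$.
\end{defn}

For a function $p$ on $\R^n$ with values in some $\C^s$, let $|p|_t=\E[|p(X)|^t]^{1/t}$, and let $p^{[j]}$ be the degree-$j$ part of its Hermite expansion. If $p$ is a degree-$d$ polynomial, then $|\nabla p|_2^2=\sum_j j|p^{[j]}|_2^2\leq d|p|_2^2$. We use two forms of Nelson's hypercontractive inequality \cite{Nelson}; see also \cite[Chapter 11]{OD}.

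\begin{lem}\label{hyperLem}
If $p$ is a degree-$d$ polynomial with values in $\C^s$ and $t\geq2$, then $|p|_t\leq(t-1)^{d/2}|p|_2$. If $B$ is a set of Gaussian measure $\beta$ and $-1\leq c\leq 1$, then
$$
\pr\left(G\in B,\ cG+\sqrt{1-c^2}\,G'\in B\right)\leq\beta^{2/(1+|c|)}.
$$
\end{lem}

We also use the anticoncentration bound of \cite[Theorem 8]{CW}.

\begin{lem}[Carbery and Wright]\label{CWLem}
For a nonzero real degree-$d$ polynomial $p$ and $\eta>0$, we have $\pr(|p(X)|\leq\eta|p|_2)=O(d\eta^{1/d})$.
\end{lem}

The next standard fact is what keeps $n$ out of our estimates.

\begin{lem}\label{complexLem}
If $p$ is a degree-$d$ polynomial and $z\in\Sph$, then
$$
\E\Big[\Big|p\Big(\sum_j z_jX_j\Big)\Big|^2\Big]\leq|z|^{2d}|p|_2^2.
$$
\end{lem}
\begin{proof}
Let $V=\sum z_jX_j$. For $s,t\in\R^n$, the expectation of $e^{t\cdot V-t\cdot t/2}$ times the conjugate of $e^{s\cdot V-s\cdot s/2}$ is $e^{|z|^2s\cdot t}$. Comparing coefficients shows that the $p^{[j]}(V)$ are orthogonal and have second moments $|z|^{2j}|p^{[j]}|_2^2$. Finally, $|z|\geq1$.
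\end{proof}

\begin{defn}
A random vector $Z$ is \emph{$(d,L)$-accurate} if it is a $2d$-design and
$$
\left|\E[e^{iP(Z)}]-\E[e^{iP(X)}]\right|\leq2^{-L}
$$
for every real degree-$d$ polynomial $P$ with $|P|_2\leq2^L$.
\end{defn}

\begin{lem}\label{accurateLem}
Let $0<\epsilon<1/2$ and $L\geq Crd\log(2rd/\epsilon)$, with $C$ large. Then a $(d,L)$-accurate vector $Z$ $\epsilon$-fools every function of $r$ degree-$d$ PTFs.
\end{lem}
\begin{proof}
We may assume that $|p_j|_2=1$ for all $j$. Let $U=(p_j(Z))_j$ and $V=(p_j(X))_j$. Let $\delta=(\epsilon/(C'rd))^{2d}$ for a large constant $C'$, and put $U'=U+\delta G$ and $V'=V+\delta G$.

At any $t\in\R^r$, the characteristic functions of $U$ and $V$ differ by at most $2^{-L}(1+2\sum|t_j|)$. This follows from accuracy if $\sum|t_j|\leq 2^L$, and is trivial otherwise. By Fourier inversion, the densities of $U'$ and $V'$ differ everywhere by at most $3r\delta^{-r-1}2^{-L}$. Their coordinates have second moments at most $2$, so each of them leaves the cube $[-1/\delta,1/\delta]^r$ with probability at most $2r\delta^2$. If $C$ is large in terms of $C'$, it follows that $U'$ and $V'$ are at total variation distance $O(r\delta)$.

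Except with probability $r\delta$, all $|\delta G_j|$ are at most $\sqrt\delta$. By Lemma \ref{CWLem}, all $|V'_j|$ therefore exceed $\sqrt{\delta}$ except with probability $O(rd\delta^{1/(2d)})$, and the same then holds for $U'$. Outside of these events, $U$ has the same signs as $U'$, and $V$ has the same signs as $V'$. The total error is $O(rd\delta^{1/(2d)})=O(\epsilon/C')$.
\end{proof}

\section{Deforming the Torus}\label{torusSec}

Let $\T=(\R/2\pi\Z)^m$, and let
$$
\A=\{\phi\in(\C/2\pi\Z)^m:|\im\phi_j|<1\textrm{ for all }j\}.
$$
We write $\langle f\rangle$ for the average of $f$ over $\T$. The goal of this section is to show that if $\T$ can be deformed into a region where a holomorphic function is small, then the average of that function is small, however complicated the deformation may be.

\begin{prop}\label{torusProp}
Let $f$ be holomorphic near the closure of $\A$, and let $B\geq2b>0$. Suppose that $|f|\leq B$ on $\A$. Suppose also that there is a continuous map $\gamma:\T\rightarrow\A$, homotopic in $\A$ to the inclusion, with $|f\circ\gamma|\leq b$. Then
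$$
|\langle f\rangle|\leq2^{O(m)}\left(\log_2(2B/b)\right)^{(m+2)^2/2}\,b.
$$
\end{prop}

We recall the Hodge theory that we need; see \cite{Griffiths} or \cite[Chapters 6, 7, 9, 10]{Voisin}. Consider a proper holomorphic submersion onto a connected open set $\Omega\subset\C$, with $m$-dimensional fibers $M_\zeta$, together with a line bundle that is ample on each fiber. Then the following hold.
\begin{itemize}
\item The spaces $H^m(M_\zeta,\C)$ form a flat vector bundle. Their primitive parts form a flat subbundle $H$, and the Lefschetz projection onto $H$ is flat. There is a smooth decomposition $H=\bigoplus_{p=0}^mH^p$, where $H^p$ consists of the classes of type $(p,m-p)$.
\item The intersection pairing gives a flat Hermitian form on $H$. The $H^p$ are orthogonal for this form, and it is definite on each of them, with alternating signs. Making these signs positive defines the \emph{Hodge metric}, with norm $\|\cdot\|$.
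\item For any K\"ahler form in the ample class, the Hodge norm of a primitive class is the $L^2$ norm of its harmonic representative. The Lefschetz projection is orthogonal for this $L^2$ norm.
\item (Griffiths transversality.) The flat derivative $\nabla_{\partial/\partial\zeta}$ sends sections of $H^p$ to sections of $H^p\oplus H^{p-1}$, and $\nabla_{\partial/\partial\bar\zeta}$ sends them to sections of $H^p\oplus H^{p+1}$.
\end{itemize}

The following Lemma sharpens the classical fact that the logarithm of the Hodge norm of a flat section is subharmonic. The computation is of a standard kind. A related statement, about a small negative power of a trace of the Hodge metric, appears in \cite{LS}. What matters for us is that the exponent depends on $m$ and not on the rank of $H$.

\begin{lem}\label{superLem}
Let $v$ be a nonzero flat section of $H$ over $\Omega$, and let $\kappa=(m+2)^{-2}$. Then $\|v\|^{-2\kappa}$ is superharmonic.
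\end{lem}
\begin{proof}
Write $\nabla_{\partial/\partial\zeta}=D'+\Theta$ and $\nabla_{\partial/\partial\bar\zeta}=D''+\Theta^*$, where $D'$ and $D''$ preserve $p$, while $\Theta$ lowers it and $\Theta^*$ raises it. Because the Hermitian form is flat, the connection $(D',D'')$ is compatible with the Hodge metric, and $\Theta^*$ is the adjoint of $\Theta$. The two flat derivatives commute. The part of this identity that lowers $p$ by one reads $D''\Theta=\Theta D''$.

Let $N=\|v\|^2$, which vanishes nowhere. Since $D'v=-\Theta v$ and $D''v=-\Theta^*v$, we have
\begin{align*}
\partial N&=\langle D'v,v\rangle+\langle v,D''v\rangle=-2\langle\Theta v,v\rangle,\\
\bar\partial\partial N&=-2\langle\Theta D''v,v\rangle-2\langle\Theta v,D'v\rangle=2\|\Theta^*v\|^2+2\|\Theta v\|^2.
\end{align*}
Let $v_p$ be the components of $v$, let $n_p=\|v_p\|$, and let $c_p=\langle\Theta v_p,v_{p-1}\rangle=\langle v_p,\Theta^*v_{p-1}\rangle$. Multiplying the two Cauchy--Schwarz bounds for $c_p$ gives
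$$
|c_p|^2\leq\tfrac12n_pn_{p-1}\left(\|\Theta v_p\|^2+\|\Theta^*v_{p-1}\|^2\right).
$$
One more use of Cauchy--Schwarz yields
$$
|\partial N|^2=4\Big|\sum_{p=1}^mc_p\Big|^2\leq\Big(\sum_{p=1}^mn_pn_{p-1}\Big)\bar\partial\partial N.
$$
The largest eigenvalue of a path on $m+1$ vertices is $2\cos(\pi/(m+2))$. Hence $\sum n_pn_{p-1}\leq\cos(\pi/(m+2))N\leq(1-2\kappa)N$, and so
$$
\bar\partial\partial(N^{-\kappa})=-\kappa N^{-\kappa-2}\left(N\bar\partial\partial N-(1+\kappa)|\partial N|^2\right)\leq0.\qedhere
$$
\end{proof}

We now express $\langle f\rangle$ through the periods of a family of double covers. Studying constant terms by analytically continuing a generating function is an idea of Duistermaat and van der Kallen \cite{DvK}.

\begin{proof}[Proof of Proposition \ref{torusProp}]
Scale so that $b=1$. The coordinates $t_j=e^{i\phi_j}$ identify $\A$ with an open subset of $(\C^*)^m\subset(\mathbb{P}^1)^m$. Write $u_j=\im\phi_j$.

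We first perturb $f$. Choose a Laurent polynomial $f_0$ that is within $1/10$ of $f$ on $\A$, and an integer $s\geq1$ such that its exponents lie in $[-2s,2s]^m$. Let $g=f_0+\sum_ac_at^a$, summed over all integer points $a$ of this box, where the $c_a$ are independent and uniform in discs centered at $0$. The radius is $10^{-m}$ when $a\in\{\pm1\}^m$, and these terms contribute at most $(2e/10)^m<0.6$ on $\A$. The other radii are positive, and small enough that $|f-g|\leq0.9$ on $\A$. Thus $|g|\leq2B$ on $\A$. After replacing $\gamma$ by a nearby smooth map, we have $|g\circ\gamma|<2$.

Define
$$
I(\zeta)=\int_{(\C/2\pi\Z)^m}|1-\zeta g|^{-1},
$$
with respect to Lebesgue measure in $\phi$. If $c$ is uniform in a disc of radius $\eta$, then $\E|c-c'|^{-1}\leq2/\eta$ for every constant $c'$. At each point some $a\in\{\pm1\}^m$ has $|t^a|=e^{\sum|u_j|}$. So for $|\zeta|=1/4$ we get $\E|1-\zeta g|^{-1}\leq8\cdot10^me^{-\sum|u_j|}$, and therefore $\E[I(\zeta)]\leq 8(40\pi)^m$.

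Let $\mathcal{L}$ be the line bundle on $(\mathbb{P}^1)^m$ associated with $s$ times the divisor $\sum_j(\{t_j=0\}+\{t_j=\infty\})$. The sections of the very ample bundle $\mathcal{L}^2$ are the Laurent polynomials with exponents in $[-2s,2s]^m$. By Bertini's theorem, the section $1-g$ almost surely has a smooth zero divisor. We fix a $g$ for which this holds and for which the average of $I$ over the circle $|\zeta|=1/4$ is $2^{O(m)}$.

Now let
$$
M_\zeta=\{y\in\mathcal{L}:y^2=1-\zeta g\},
$$
a double cover of $(\mathbb{P}^1)^m$. It is smooth for $\zeta=1$, and hence for all $\zeta$ outside a finite set. Let $\Omega$ be the disc $|\zeta|<1/2$ with this finite set removed. Over $\Omega$ the $M_\zeta$ form a family of the kind described above, with the pullback of $\mathcal{O}(1,\ldots,1)$ as the ample bundle. Since $|\zeta g\circ\gamma|<1$, the principal square root lifts $\gamma$ to a cycle $\gamma_\zeta$ in $M_\zeta$ that varies continuously over all of $\Omega$. The primitive part $v(\zeta)$ of the Poincar\'e dual of $\gamma_\zeta$ is therefore a single-valued flat section of $H$.

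We claim that $\|v(\zeta)\|=2^{O(m)}$ when $|\zeta|<1/(2B)$. For such $\zeta$ the principal square root lifts all of $\A$ to an open subset of $M_\zeta$, so $\gamma_\zeta$ is homotopic to the lift of $\T$. Fix a smooth $\beta:\R\rightarrow[0,1]$ with integral $1$ and compact support in $(-1,1)$. Up to sign, the dual class is represented by the form $\alpha=\bigwedge_j\beta(u_j)du_j$ on the lift of $\A$. The $L^2$ norm of a $1$-form on a surface is conformally invariant. So the squared norm of $\alpha$ for the product Fubini--Study metric is $(2\pi\int\beta^2)^m\leq(2\pi)^m$. The pullback of the Fubini--Study form to $M_\zeta$ is semipositive, and positive on the support of $\alpha$. Taking convex combinations with a K\"ahler form in the same class, we see that it is a limit of K\"ahler forms in that class. Harmonic forms minimize the $L^2$ norm, and so $\|v(\zeta)\|^2\leq(2\pi)^m$.

Next we claim that
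\begin{equation}\label{normEqn}
\|v(\zeta)\|\leq(2\pi)^{m/2}(\log_2(2B))^{1/(2\kappa)}\qquad\textrm{for }\zeta\in\Omega,\ |\zeta|=1/4.
\end{equation}
We may assume that $v\neq0$. By Lemma \ref{superLem}, $\psi=\|v\|^{-2\kappa}$ is superharmonic on $\Omega$. Being positive, it extends superharmonically across the finitely many punctures. It is at least $(2\pi)^{-m\kappa}$ on the circle $|\zeta|=1/(4B)$. The minimum principle on the annulus $1/(4B)<|\zeta|<1/2$ then gives
$$
\psi(\zeta)\geq(2\pi)^{-m\kappa}\,\frac{\log(1/(2|\zeta|))}{\log(2B)},
$$
and Equation \eqref{normEqn} follows.

Finally, consider the meromorphic form $\omega_\zeta=y^{-1}d\phi_1\wedge\cdots\wedge d\phi_m$ on $M_\zeta$. We have $|\int\omega_\zeta\wedge\bar\omega_\zeta|=2^{m+1}I(\zeta)$. When this is finite, $\omega_\zeta$ is square integrable, and so it is holomorphic on all of $M_\zeta$. It is then primitive, has squared Hodge norm $2^{m+1}I(\zeta)$, and pairs only with the primitive part of the class dual to $\gamma_\zeta$. Therefore the function
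$$
\Pi(\zeta)=\int_\gamma(1-\zeta g)^{-1/2}d\phi_1\wedge\cdots\wedge d\phi_m=\int_{\gamma_\zeta}\omega_\zeta
$$
satisfies $|\Pi(\zeta)|\leq\|v(\zeta)\|\sqrt{2^{m+1}I(\zeta)}$ on $\Omega$. The first expression shows that $\Pi$ is holomorphic on the whole disc $|\zeta|<1/2$. By Stokes' theorem, $\Pi'(0)=\frac12(2\pi)^m\langle g\rangle$. Cauchy's formula on the circle $|\zeta|=1/4$, Equation \eqref{normEqn} and our choice of $g$ now give $|\langle g\rangle|\leq2^{O(m)}(\log_2(2B))^{1/(2\kappa)}$. Since $|\langle f\rangle-\langle g\rangle|\leq1$, we are done.
\end{proof}

\section{Stationary Points}\label{stationarySec}

In this section $m$ is large, $d\leq m$, $P$ is a real degree-$d$ polynomial on $\R^n$, and $\xi$ is a nonzero real number.

Let $e_0,\ldots,e_m$ be the standard basis of $\C^{m+1}$. Let $J_j$ be the matrix that sends $e_0$ to $e_j$, sends $e_j$ to $-e_0$, and kills the other basis vectors. For $\phi\in\C^m$, put
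$$
z(\phi)=e^{\phi_1J_1}\cdots e^{\phi_mJ_m}e_0\in\Sph.
$$
These are spherical coordinates, and $z_m(\phi)=\sin(\phi_m)$. Each $J_j$ has operator norm $1$, so
\begin{equation}\label{coordEqn}
|z(\phi)-e_0|,\ |\partial_jz(\phi)-e_j|\leq e^{\sum_i|\phi_i|}-1.
\end{equation}
Given $\mathbf{X}=(X_0,\ldots,X_{m-1})$ and $y\in\C^n$, define
$$
q_y(\phi)=P\Big(\sum_{j=0}^{m-1}z_j(\phi)X_j+z_m(\phi)y\Big).
$$
This is a trigonometric polynomial of degree at most $d$ in each $\phi_j$. The construction is a higher-dimensional version of the restriction to circles used in \cite{Kane11}.

\begin{defn}
Given $\mathbf{X}$ and $\xi$, a vector $y\in\C^n$ is \emph{$\rho$-stationary} if there is a $\phi\in\C^m$ with
$$
|\phi|\leq\rho\qquad\textrm{and}\qquad|\nabla q_y(\phi)-\xi e_m|\leq\rho|\xi|.
$$
\end{defn}

\begin{defn}
Let $\mu$ be the distribution on $\C^n$ of $6G+i\sqrt{35}\,G'$.
\end{defn}

The constants are chosen so that $6^2+(i\sqrt{35})^2=1$. Our aim is the following.

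\begin{prop}\label{stationaryProp}
Let $\rho=m^{-43}$. Except with probability $8^{-m}$ over $\mathbf{X}$, the set of $3\rho$-stationary vectors has $\mu$-measure at most $e^{-m^4}$.
\end{prop}

The gap between the two probabilities will be essential later. We start with a bound on the real points near a complex variety. The method, which compares upper and lower bounds for the volume of the variety, goes back at least to Demmel \cite{Demmel}. We use two classical facts about a variety $V\subset\C^N$ of pure dimension $s$ (see \cite{Chirka}). By Lelong's inequality, the part of $V$ within distance $R$ of one of its points has volume at least $\pi^sR^{2s}/s!$. By Wirtinger's formula, the volume form of $V$ is the sum of the pullbacks of the volume form of $\C^s$ under the $\binom{N}{s}$ coordinate projections.

\begin{lem}\label{tubeLem}
Let $V\subset\C^N$ be an algebraic variety of pure codimension $q$ and degree at most $D$, and let $X$ be a standard Gaussian in $\R^N$. Then for all $\delta>0$,
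$$
\pr(\mathrm{dist}(X,V)\leq\delta)\leq e^3D(N^{3/2}\delta)^q.
$$
\end{lem}
\begin{proof}
Let $s=N-q$, $\lambda=\sqrt N\delta$ and $\Phi(x)=\int_Ve^{-|v-x|^2/\lambda^2}dv$. Suppose that $x$ is within $\delta$ of some $v_0\in V$. Then $|v-x|^2\leq(1+1/N)|v-v_0|^2+(N+1)\delta^2$. Lelong's inequality gives
$$
\Phi(x)\geq e^{-2}\left(\frac{\pi\lambda^2}{1+1/N}\right)^s\geq e^{-3}(\pi\lambda^2)^s.
$$
On the other hand, $\E[\Phi(X)]=\int_V\prod_j\sigma(v_j)\,dv$, where $\sigma(a)$ is the mean of $e^{-|a-x|^2/\lambda^2}$ over a standard real Gaussian $x$. The function $\sigma$ is at most $\lambda$, and its integral over $\C$ is $\pi\lambda^2$. Almost every fiber of a coordinate projection $V\rightarrow\C^s$ has at most $D$ points. Hence Wirtinger's formula gives $\E[\Phi(X)]\leq\binom NqD\lambda^q(\pi\lambda^2)^s$. Now apply Markov's inequality.
\end{proof}

For a polynomial $Q$ on $\C^N$ and $z\in\Sph$, let $DQ(z)=\nabla Q(z)-(z\cdot\nabla Q(z))z$ be the gradient of $Q$ along $\Sph$. Note that $z\cdot DQ(z)=0$.

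\begin{lem}\label{frameLem}
Let $Q$ be a degree-$d$ polynomial on $\C^N$, let $1\leq q<N$ and $\tau>0$, and let $e_0,\ldots,e_q$ be a uniformly random orthonormal frame in $\R^N$. Let $\mathcal{E}$ be the event that some $z\in\Sph$ satisfies
$$
|z-e_0|\leq\tau,\qquad DQ(z)\neq0,\qquad|e_j\cdot DQ(z)|\leq\tau|DQ(z)|\ \textrm{ for }1\leq j\leq q.
$$
Then $\pr(\mathcal{E})\leq100(5dN^5\tau)^q$.
\end{lem}
\begin{proof}
Consider the set of $(s,x,u_1,\ldots,u_q)\in\C\times(\C^N)^{q+1}$ with
$$
s\neq0,\qquad s^2=x\cdot x,\qquad DQ(x/s)\neq0,\qquad u_j\cdot DQ(x/s)=0\ \textrm{ for all }j.
$$
If it is empty, then so is $\mathcal{E}$. Otherwise it is a vector bundle of rank $q(N-1)$ over a smooth variety of dimension $N$. It is also Zariski open in the common zero set of $s^2-x\cdot x$ and the $q$ polynomials $s^{d+1}u_j\cdot DQ(x/s)$, which have degree at most $d+2$. Its closure is thus a union of components of that zero set, and has degree at most $2(d+2)^q$ by B\'ezout's inequality \cite{Heintz}. Forgetting $s$ is a finite map on this closure. The image is a variety $V\subset\C^{N(q+1)}$ of pure codimension $q$ and degree at most $2(d+2)^q$.

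We may obtain the frame by applying Gram--Schmidt to independent real Gaussian vectors $x,u_1,\ldots,u_q$. The length $R$ of $(x,u_1,\ldots,u_q)$ is independent of the frame, and $R\leq\sqrt2N$ with probability at least $1/2$.

Suppose that $\mathcal{E}$ holds, and write $\eta=DQ(z)$. Then $|e_0\cdot\eta|=|(e_0-z)\cdot\eta|\leq\tau|\eta|$. Each $u_j$ lies in the span of the frame, so $|u_j\cdot\eta|\leq\sqrt N\tau|u_j||\eta|$. Replace $x$ by $|x|z$, and replace $u_j$ by $u_j-(u_j\cdot\eta)\bar\eta/|\eta|^2$. This moves us a distance of at most $\sqrt N\tau R$, and we arrive at a point of $V$ (take $s=|x|$). By Lemma \ref{tubeLem}, in dimension at most $N^2$,
$$
\tfrac12\pr(\mathcal{E})\leq 2e^3(d+2)^q\left(N^3\cdot\sqrt2N^{3/2}\tau\right)^q.\qedhere
$$
\end{proof}

The next Lemma says that even a very small set is likely to meet a random subspace of moderate dimension.

\begin{lem}\label{hitLem}
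Let $\mathbf{G},\mathbf{G}'$ be independent $n\times h$ standard Gaussian matrices, and let $B\subset\C^n$ have $\mu(B)\geq e^{-\sqrt h}$. With probability at least $1/15$, there is a unit vector $v\in\R^h$ with $(6\mathbf{G}+i\sqrt{35}\,\mathbf{G}')v\in B$.
\end{lem}
\begin{proof}
Let $\beta=\mu(B)$, and let $U$ be the fraction of the vectors $v\in\{\pm h^{-1/2}\}^h$ that have this property. Then $\E[U]=\beta$. By Lemma \ref{hyperLem}, two vectors $v,v'$ both have the property with probability at most
$$
\beta^{2/(1+|v\cdot v'|)}\leq\beta^2e^{2\sqrt h|v\cdot v'|}.
$$
For random $v$ and $v'$, the number $v\cdot v'$ is an average of $h$ independent signs. Hence $\E[U^2]\leq2e^2\beta^2$, and $\pr(U>0)\geq1/(2e^2)>1/15$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stationaryProp}]
Let $h=m^8$, $N=m+2h$ and $\tau=m\rho$. Let $\mathbf{Z}$ be the $n\times N$ Gaussian matrix $(\mathbf{X},\mathbf{G},\mathbf{G}')$, and let $Q(z)=P(\mathbf{Z}z)$. Let $\mathcal{E}$ be the event of Lemma \ref{frameLem} for this $Q$, with the first $m$ standard basis vectors $e_0,\ldots,e_{m-1}$ as the frame. The law of $\mathbf{Z}$ is unchanged by right multiplication by an orthogonal matrix, so $\pr(\mathcal{E})$ is the same as it would be for a random frame. As $d\leq m$ and $N\leq3m^8$, we get
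$$
\pr(\mathcal{E})\leq100(1215/m)^{m-1}\leq8^{-m}/15.
$$
By Lemma \ref{hitLem}, it now suffices to show that $\mathcal{E}$ holds whenever some $y=(6\mathbf{G}+i\sqrt{35}\,\mathbf{G}')v$, with $v$ a real unit vector, is $3\rho$-stationary.

Let $\iota:\C^{m+1}\rightarrow\C^N$ be the linear map that fixes $e_0,\ldots,e_{m-1}$ and sends $e_m$ to $(0,6v,i\sqrt{35}\,v)$. It preserves the dot product, its operator norm is at most $9$, and $q_y(\phi)=Q(\iota z(\phi))$. Let $\phi$ be a point witnessing stationarity, and put $z^*=\iota z(\phi)\in\Sph$ and $\eta=DQ(z^*)$. The right side of Equation \eqref{coordEqn} is at most $\sigma=6\sqrt m\rho$. In particular, $|z^*-e_0|\leq9\sigma\leq\tau$.

Since $z(\phi)\cdot\partial_jz(\phi)=0$, we have $\partial_jq_y(\phi)=\eta\cdot\iota\partial_jz(\phi)$. Taking $j=m$ gives $|\xi|/2\leq9(1+\sigma)|\eta|$, so that $\eta\neq0$ and $|\xi|\leq20|\eta|$. Taking $j<m$ gives
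$$
|e_j\cdot\eta|\leq3\rho|\xi|+9\sigma|\eta|\leq(60\rho+9\sigma)|\eta|\leq\tau|\eta|.
$$
Thus $\mathcal{E}$ holds.
\end{proof}

\section{From Gaussians to Designs}\label{designSec}

We now show that if a system of equations is almost never close to being satisfied under $\mu$, then it is almost never satisfied by a design.

\begin{prop}\label{designProp}
Let $m\geq2$, $M\geq1$ and $0<\beta<1$, and let $\mathcal{D}$ be the open ball of radius $2$ about $0$ in $\C^{2m}$. Let $g:\mathcal{D}\times\C^n\rightarrow\C^m$ be holomorphic, with $g(w,\cdot)$ a degree-$d$ polynomial for each $w$. Suppose that for every $w\in \mathcal{D}$,
$$
\|g(w,\cdot)\|_{L^2(\mu)},\ \|\nabla_wg(w,\cdot)\|_{L^2(\mu)}\leq M\qquad\textrm{and}\qquad\mu\{y:|g(w,y)|\leq1\}\leq\beta.
$$
If $Y$ is a $2(k+d)$-design in $\R^n$, then
$$
\pr\left(g(w,Y)=0\textrm{ for some }|w|\leq3/2\right)\leq(m^dM)^{O(m)}\left(\beta^{1/4}+2^{-k}\right).
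$$
\end{prop}

We rely on two theorems whose constants do not depend on the dimension. In both of them, $\Omega\subset\C^N$ is a pseudoconvex domain, $\psi$ is a plurisubharmonic function on $\Omega$, and integrals are taken over $\Omega$ with respect to Lebesgue measure. See \cite[Chapter VIII]{Demailly} for proofs.

\begin{lem}[H\"ormander \cite{Hormander}]\label{HormanderLem}
Suppose that $\psi(z)-c|z|^2$ is plurisubharmonic for some $c>0$. For every $\bar\partial$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2e^{-\psi}<\infty$, there is a function $u$ with $\bar\partial u=\alpha$ and
$$
\int|u|^2e^{-\psi}\leq O(1/c)\int|\alpha|^2e^{-\psi}.
$$
\end{lem}

\begin{lem}[Skoda \cite{Skoda}]\label{SkodaLem}
Let $g:\Omega\rightarrow\C^m$ and $f:\Omega\rightarrow\C$ be holomorphic, where $g\not\equiv0$ and $2\leq m\leq N$. If $\int|f|^2|g|^{-2m-2}e^{-\psi}<\infty$, then there is a holomorphic $h:\Omega\rightarrow\C^m$ with $f=g\cdot h$ and
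$$
\int|h|^2|g|^{-2m}e^{-\psi}\leq m\int|f|^2|g|^{-2m-2}e^{-\psi}.
$$
\end{lem}

We also need to know that an entire function with bounded norm under $\mu$ is close to a low-degree polynomial on $\R^n$. Let $h^{[\leq k]}=\sum_{j\leq k}h^{[j]}$, where the Hermite expansion is that of the restriction of $h$ to $\R^n$.

\begin{lem}\label{truncLem}
If $h:\C^n\rightarrow\C^s$ is entire and $\|h\|_{L^{4/3}(\mu)}\leq1$, then $|h|_4\leq2$, and $|h-h^{[\leq k]}|_4\leq2^{-k}$ for all $k\geq0$.
\end{lem}
\begin{proof}
For real $x$, let $\tilde h(x)=\E[h(6x+i\sqrt{35}\,G')]$. By Jensen's inequality, $|\tilde h|_{4/3}\leq1$. For almost every $x$, the mean value property gives
$$
h(x)=\E\left[h\left(x+\sqrt{35}(G+iG')\right)\right]=\E\left[\tilde h\left(\tfrac16x+\tfrac{\sqrt{35}}6G\right)\right].
$$
So on $\R^n$ the function $h$ is obtained from $\tilde h$ by the Ornstein--Uhlenbeck operator with correlation $1/6$, and $h^{[j]}=6^{-j}\tilde h^{[j]}$. By H\"older's inequality and Lemma \ref{hyperLem},
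$$
|\tilde h^{[j]}|_2^2\leq|\tilde h|_{4/3}|\tilde h^{[j]}|_4\leq3^{j/2}|\tilde h^{[j]}|_2.
$$
Hence $|\tilde h^{[j]}|_4\leq3^j$, and $|h^{[j]}|_4\leq2^{-j}$. The series $\sum h^{[j]}$ therefore converges in $L^4$. Its sum is $h$, because a function in $L^{4/3}$ is determined by its Hermite coefficients.
\end{proof}

\begin{proof}[Proof of Proposition \ref{designProp}]
In this proof, $a\lesssim b$ means $a\leq(m^dM)^{O(m)}b$. Let $\nu$ be the product of the uniform probability measure on $\mathcal{D}$ with $\mu$. Its density is a constant times $e^{-\psi_0}$, where
$$
\psi_0=|\re y|^2/72+|\im y|^2/70.
$$
For fixed $w$, we may view $g$ as a degree-$d$ polynomial in $(G,G')$. This shows that $\|\nabla_yg(w,\cdot)\|_{L^2(\mu)}\leq\sqrt dM$. Lemma \ref{hyperLem} then gives
\begin{equation}\label{gBoundEqn}
\|\nabla g\|_{L^4(\nu)},\ \big\||g|^m\big\|_{L^4(\nu)},\ \big\||g|^{m+1}\big\|_{L^4(\nu)}\lesssim1.
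\end{equation}

Let $\chi=\chi_0(|g|^2)$, where $\chi_0:\R\rightarrow[0,1]$ is a fixed smooth function equal to $0$ below $1/4$ and to $1$ above $1$. Then $|\bar\partial\chi|=O(|\nabla g|)$, and $\bar\partial\chi$ vanishes unless $1/2\leq|g|\leq1$. Apply Lemma \ref{HormanderLem} on $\mathcal{D}\times\C^n$ with
$$
\psi=|w|^2+\psi_0+(m+1)\log|g|^2
$$
and $c=1/72$. As $|w|^2\leq4$, we obtain a $u$ with $\bar\partial u=\bar\partial\chi$ and
$$
\int|u|^2|g|^{-2m-2}d\nu\lesssim\int_{|g|\leq1}|\nabla g|^2d\nu\lesssim\beta^{1/2}.
$$
The function $f=\chi-u$ is holomorphic, and $\int|f|^2|g|^{-2m-2}d\nu\lesssim1$. Lemma \ref{SkodaLem} with the weight $\psi_0$ gives $f=g\cdot h$, where $\int|h|^2|g|^{-2m}d\nu\lesssim1$. By H\"older's inequality and Equation \eqref{gBoundEqn},
\begin{equation}\label{hBoundEqn}
\|h\|_{L^{4/3}(\nu)}\lesssim1,\qquad\|1-f\|_{L^{4/3}(\nu)}\leq\beta^{3/4}+\|u\|_{L^{4/3}(\nu)}\lesssim\beta^{1/4}.
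\end{equation}

Now truncate $h$ in the variable $y$, and set
$$
R=1-g\cdot h^{[\leq k]}=(1-f)+g\cdot(h-h^{[\leq k]}).
$$
This is a polynomial of degree at most $k+d$ in $y$. It is also holomorphic in $w$. Indeed, by the sub-mean value inequality, $|h(w,x)|$ is bounded locally uniformly in $w$ by a multiple of $\int_{\mathcal{D}}|h(w',x)|dw'$. This last function has finite Gaussian $L^4$ norm by Lemma \ref{truncLem}, so the Hermite coefficients of $h(w,\cdot)$ are holomorphic.

Since $Y$ is a $2(k+d)$-design, $\E|R(w,Y)|\leq|R(w,\cdot)|_2$. By Lemma \ref{truncLem}, we have $|g(w,\cdot)|_4\leq2M$ and, for almost every $w$,
$$
|R(w,\cdot)|_2\leq2\|1-f(w,\cdot)\|_{L^{4/3}(\mu)}+2M\cdot2^{-k}\|h(w,\cdot)\|_{L^{4/3}(\mu)}.
$$
Averaging over $w$ and using Equation \eqref{hBoundEqn}, we find that
$$
\E_Y\E_{w\in\mathcal{D}}|R(w,Y)|\lesssim\beta^{1/4}+2^{-k}.
$$
If $g(w_0,Y)=0$ for some $|w_0|\leq3/2$, then $R(w_0,Y)=1$. The sub-mean value inequality on the ball of radius $1/2$ about $w_0$ then gives $\E_{w\in\mathcal{D}}|R(w,Y)|\geq4^{-4m}$. Markov's inequality finishes the proof.
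\end{proof}

\section{Proof of Theorem \ref{MainThm}}\label{mainSec}

For a real degree-$d$ polynomial $P$ and a design $Y$ independent of $X$, let
$$
F(\theta)=\E\left[e^{iP(\cos(\theta)X+\sin(\theta)Y)}\right].
$$
We write $\widehat{U}(\xi)=\frac1{2\pi}\int_0^{2\pi}U(\theta)e^{-i\xi\theta}d\theta$ for the Fourier coefficients of a periodic function $U$. We first show that $F$, once localized near $0$, has very small high frequencies.

\begin{lem}\label{decayLem}
Let $m$ be a large integer. Suppose that $d\leq m$, that $|P|_2\leq2^m$, and that $Y$ is a $4m^4$-design. Let $K=m^{92}$ and $W(\theta)=e^{K(\cos\theta-1)}$. Then $|\widehat{FW}(\xi)|\leq2^{-m}$ for every integer $\xi$ with $3K\leq|\xi|\leq2^m$.
\end{lem}
\begin{proof}
We use the notation of Section \ref{stationarySec}, with $\rho=m^{-43}$ and with $\mathbf{X}$ independent of $Y$. Define
$$
f(\phi)=\exp\Big(iq_Y(\phi)-i\xi\phi_m+K\sum_{j=1}^m(\cos\phi_j-1)\Big),
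$$
which is holomorphic on $(\C/2\pi\Z)^m$. For real $\phi$, the vector $\sum_{j<m}z_j(\phi)X_j$ is distributed as $\cos(\phi_m)X$. So if $c=\widehat{W}(0)$, then
\begin{equation}\label{coefEqn}
\E[\langle f\rangle]=c^{m-1}\widehat{FW}(\xi),\qquad|\langle f\rangle|\leq c^m,\qquad 1/K\leq c\leq1.
\end{equation}
The lower bound on $c$ comes from $W(\theta)\geq e^{-K\theta^2/2}$.

We begin by bounding $S(y)=\sup_{\A}|q_y|$. Expanding $q_y$ in its Fourier series gives $S(y)^2\leq e^{2md}(2d+1)^m\langle|q_y|^2\rangle$. For real $\phi$, Lemma \ref{complexLem} shows that $\E|q_y(\phi)|^2\leq81^d|P|_2^2$ when $y\sim\mu$. When $y=Y$, this expectation is $|P|_2^2$. In both cases $\E[S(y)^2]\leq2^{3m^2}$. Hence each of the bounds
$$
S(Y)\leq2^{2m^2},\qquad\|S\|_{L^2(\mu)}\leq2^{2m^2}
$$
fails with probability at most $2^{-m^2}$.

Next we show that $Y$ is rarely $\rho$-stationary. Fix an $\mathbf{X}$ that satisfies the second of these bounds and the conclusion of Proposition \ref{stationaryProp}. For $w=(w',w'')\in\C^m\times\C^m$, let
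$$
g(w,y)=\frac{(\nabla q_y)(\rho w')-\xi e_m}{\rho|\xi|}-w''.
$$
If $|w|<2$ and $|g(w,y)|\leq1$, then $y$ is $3\rho$-stationary. Since $\rho|\xi|\geq1$, Cauchy's estimates bound $|g|$ and $|\nabla_wg|$ by $m^{O(1)}(1+S(y))$ for $|w|<2$. So Proposition \ref{designProp} applies with $M=2^{3m^2}$, $\beta=e^{-m^4}$ and $k=m^4$. If $Y$ is $\rho$-stationary, then $g(w,Y)=0$ for some $|w|\leq\sqrt2$. This has probability at most
$$
2^{O(m^3)}\left(e^{-m^4/4}+2^{-m^4}\right)\leq8^{-m}.
$$
Altogether, except with probability $4\cdot8^{-m}$ over $\mathbf{X}$ and $Y$, the vector $Y$ is not $\rho$-stationary and $S(Y)\leq2^{2m^2}$.

Suppose that this is the case. Let $h=\log|f|$ and $A=K\rho^2/20=m^6/20$. The length of the real gradient of $h$ equals that of the holomorphic gradient of the exponent of $f$. So on the complex ball $|\phi|\leq\rho$,
$$
|\nabla h|\geq|\nabla q_Y-\xi e_m|-2K|\phi|\geq\rho|\xi|-2K\rho\geq K\rho.
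$$
For $\phi\in[-\pi,\pi]^m$ we have $h(\phi)\leq-K|\phi|^2/5$, and so $h(\phi)>-A$ only if $|\phi|<\rho/2$. Move each such $\phi$ along the vector field $-\nabla h/|\nabla h|^2$ for time $h(\phi)+A$, and leave the rest of $\T$ where it is. The flow lowers $h$ at unit rate. A point travels a distance of at most $A/(K\rho)=\rho/20$, so it stays in the ball. The running time depends continuously on $\phi$. We have therefore produced a homotopy in $\A$ from the inclusion of $\T$ to a map on whose image $|f|\leq e^{-A}$.

On $\A$ we have $\log|f|\leq S(Y)+|\xi|+3Km$. Thus Proposition \ref{torusProp} applies with $b=e^{-A}$ and $\log_2(2B/b)\leq2^{3m^2}$. It gives $|\langle f\rangle|\leq2^{O(m^4)}e^{-A}$. By Equation \eqref{coefEqn},
$$
|\widehat{FW}(\xi)|\leq4\cdot8^{-m}+K^m2^{O(m^4)}e^{-m^6/20}\leq2^{-m}.\qedhere
$$
\end{proof}

We can now analyze a single step of the generator.

\begin{prop}\label{stepProp}
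Let $L$ be a large integer. Suppose that $d\leq L$, that $|P|_2\leq2^L$, and that $Y$ is an $L^{21}$-design. Then $|F(\theta)-F(0)|\leq2^{-L}$ whenever $|\theta|\leq L^{-461}$.
\end{prop}
\begin{proof}
Let $m=L^5$, take $K=L^{460}$ and $W$ as in Lemma \ref{decayLem}, and let $U=(F-F(0))W$. We will bound the $L^{th}$ derivative of $U$.

We first need a crude bound on a slightly higher derivative. The function $q(\theta)=P(\cos(\theta)X+\sin(\theta)Y)$ is a trigonometric polynomial of degree at most $d$. Its maximum modulus $S$ is at most $\sqrt{2d+1}$ times its root mean square. Since $Y$ is a $2Ld$-design, Lemma \ref{hyperLem} gives
$$
\E[S^{2L}]^{1/(2L)}\leq\sqrt{2d+1}\,(2L)^{d/2}2^L=2^{O(L\log L)}.
$$
Bernstein's inequality and the chain rule bound the $j^{th}$ derivative of $e^{iq}$ by $(jd(1+S))^j$. So for $j\leq L+2$ we may differentiate $F$ under the expectation, and $|F^{(j)}|\leq2^{O(L^2\log L)}$. Also $|W^{(j)}|\leq(jK)^j$ for $j\geq 1$. It follows that $|U^{(L+2)}|\leq2^{L^3}$.

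We now have three bounds on $|\widehat U(\xi)|$. It is always at most $2$. For $3K\leq|\xi|\leq2^{L^3}$ it is at most $2^{1-m}$, by Lemma \ref{decayLem} applied to $P$ and to the zero polynomial. For larger $|\xi|$ it is at most $2^{L^3}|\xi|^{-L-2}$. Therefore
$$
|U^{(L)}|\leq\sum_\xi|\xi|^L|\widehat U(\xi)|\leq12K(3K)^L+2^{L^3+L^4+2-L^5}+2\leq(4K)^{L+1}.
$$

For $1\leq j<L$, the number $F^{(j)}(0)$ is the expectation of $e^{iP(X)}$ times a polynomial in $X$ and $Y$ that has degree at most $j$ in $Y$. It is thus unchanged if $Y$ is replaced by a Gaussian. But in that case $F$ is constant. Hence $U$ and its first $L-1$ derivatives vanish at $0$. For $|\theta|\leq L^{-461}$, Taylor's theorem gives
$$
|U(\theta)|\leq(4K)^{L+1}|\theta|^L\leq4K(4/L)^L\leq2^{-L-1}.
$$
Since $W(\theta)\geq1/2$ for such $\theta$, the result follows.
\end{proof}

The Theorem follows by iterating, as in \cite{Kane14}.

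\begin{proof}[Proof of Theorem \ref{MainThm}]
By Lemma \ref{accurateLem}, it is enough to show that $Z$ is $(d,L)$-accurate. For $0\leq j\leq\ell$, let
$$
S_j=\sin(\theta)\sum_{s=1}^j\cos(\theta)^{s-1}Y_s,\qquad Z_j=S_j+\cos(\theta)^jX.
$$
In $Z$ and in each $Z_j$ the squares of the weights sum to $1$, so all of these vectors are $2d$-designs.

Let $P$ be a real degree-$d$ polynomial with $|P|_2\leq2^L$, and let $P_j(x)=P(S_j+\cos(\theta)^jx)$. For $j<\ell$,
$$
P(Z_j)=P_j(X),\qquad P(Z_{j+1})=P_j(\cos(\theta)X+\sin(\theta)Y_{j+1}).
$$
We have $\E[|P_j|_2^2]=\E[P(Z_j)^2]=|P|_2^2$. So $|P_j|_2\leq2^{3L}$ except with probability $2^{-4L}$ over $S_j$. Conditioning on $S_j$ and using Proposition \ref{stepProp} with $3L$ in place of $L$, we get
$$
\left|\E[e^{iP(Z_{j+1})}]-\E[e^{iP(Z_j)}]\right|\leq2^{-3L}+2\cdot2^{-4L}.
$$

It remains to compare $Z_\ell$ with $Z$. The value of $\E[(P(Z)-P(Z_\ell))^2]$ is the same as if all of the $Y_j$ were Gaussian. In that case $Z$ and $Z_\ell$ are Gaussians with correlation $1-\lambda$, where $\lambda=\cos(\theta)^{2\ell}\leq e^{-L^2}$. So this value is
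$$
2\sum_j(1-(1-\lambda)^j)|P^{[j]}|_2^2\leq2d\lambda|P|_2^2.
$$
Since $Z_0=X$, we conclude that
$$
\left|\E[e^{iP(Z)}]-\E[e^{iP(X)}]\right|\leq2\ell\,2^{-3L}+\sqrt{2d}\,e^{-L^2/2}2^L\leq2^{-L}.\qedhere
$$
\end{proof}

\section{Finite Entropy Version}\label{finiteSec}

To obtain a PRG we must sample the designs from short seeds and round the output. Both steps are routine. The first Lemma is the quadrature construction of \cite{Kane14}, and the second follows the treatment of rounding in \cite{Kane11}.

\begin{lem}\label{sampleLem}
For $0<\eta<1/2$, a seed of length $O(k\log(nk/\eta))$ suffices to generate a vector in $\R^n$ within total variation distance $\eta$ of a $k$-design. The entries of both vectors are at most $2\sqrt k$ in absolute value, and the generated vector can be computed to $s$ bits in time $\poly(n,k,s,\log(1/\eta))$.
\end{lem}
\begin{proof}
Gauss--Hermite quadrature gives a one-dimensional $k$-design supported on the $k$ roots of the $k^{th}$ Hermite polynomial. These lie in $[-2\sqrt k,2\sqrt k]$, and the roots and weights can be approximated in polynomial time. The quantile function of this design is a step function with fewer than $k$ jumps. Applying it to $n$ uniform elements of $[0,1]$ that are $k$-independent gives a $k$-design in $\R^n$.

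Such elements can be made from $k$-independent $b$-bit strings, which cost $O(k(b+\log n))$ random bits, followed by fully independent lower bits. The generator uses only the first $b$ bits, and locates each jump to within $2^{-b}$. It picks the same roots as the design except with probability $O(nk2^{-b})$. Take $b=O(\log(nk/\eta))$.
\end{proof}

\begin{lem}\label{roundLem}
Suppose that $Z$ takes values in $[-R,R]^n$, where $R\geq1$, and that it $\epsilon$-fools all functions of $r$ degree-$d$ PTFs. Suppose that each coordinate of $Z'$ is within $(\epsilon/(2ndR))^{Cd}$ of the corresponding coordinate of $Z$, with $C$ large. Then $Z'$ $O(r\epsilon)$-fools all such functions.
\end{lem}
\begin{proof}
Let $p$ be a degree-$d$ polynomial with $|p|_2=1$. Expanding $p$ in Hermite polynomials shows that its gradient is at most $(2ndR)^{O(d)}$ on $[-2R,2R]^n$. Hence $|p(Z)-p(Z')|\leq\lambda$, where $\lambda=(\epsilon/d)^d$. Since $Z$ fools functions of the sign of $p-\lambda$ and of the sign of $p+\lambda$, Lemma \ref{CWLem} gives $\pr(|p(Z)|\leq\lambda)=O(\epsilon)$. Outside of this event, $p(Z)$ and $p(Z')$ have the same sign. Now take a union bound over the $r$ polynomials.
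\end{proof}

Combining these Lemmas with Theorem \ref{MainThm}, applied with a smaller $\epsilon$, we get a PRG with rational outputs and seed length
\begin{equation}\label{basicSeedEqn}
\poly(r,d,\log(1/\epsilon))\log(2n).
\end{equation}
We call it the basic generator. To improve the dependence on $n$, we first apply a pseudorandom projection. This strategy was used for halfspaces in \cite{KoM,CDS}, and fully random projections of Gaussian polynomials were studied in \cite{GKR}. We need a version that uses only $O(d)$ moments.

\begin{lem}\label{projectLem}
Let $L\geq d$ be a large integer and let $N=2^{12L}$. Let $B$ be a random $n\times N$ matrix whose entries form a $4d$-design, and let $t$ be an independent uniform unit vector in $\R^N$. Then $Bt$ is $(d,L)$-accurate.
\end{lem}
\begin{proof}
Clearly $Bt$ is a $2d$-design. Let $P$ be a real degree-$d$ polynomial with $|P|_2\leq2^L$. Let $\Psi=e^{iP}$ and $x_\alpha=\cos(\alpha)X+\sin(\alpha)Bt$, and put
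$$
\Sigma=\frac{B(I-tt^T)B^T}{N-1}.
$$
For a smooth vector field $V$ on $\R^N$, the divergence theorem on the sphere says that $(N-1)\E[t\cdot V(t)]=\E[\mathrm{tr}((I-tt^T)\nabla V(t))]$. Apply this to $V=B^T\nabla\Psi(x_\alpha)$, and apply Gaussian integration by parts in $X$. We get
\begin{align*}
\frac{d}{d\alpha}\E[\Psi(x_\alpha)]&=\E\left[\nabla\Psi(x_\alpha)\cdot(\cos(\alpha)Bt-\sin(\alpha)X)\right]\\
&=\sin(\alpha)\cos(\alpha)\,\E\left[\mathrm{tr}\left((\Sigma-I)\nabla^2\Psi(x_\alpha)\right)\right].
\end{align*}
Here $\nabla^2\Psi=e^{iP}(iA_1-A_2)$, where $A_1=\nabla^2P$ and $A_2=\nabla P\,\nabla P^T$.

The square of $\mathrm{tr}((\Sigma-I)A_j(x_\alpha))$ is a polynomial of degree at most $4d$ in $B$, so its expectation may be computed for Gaussian $B$. In that case, given $t$, the vector $x_\alpha$ is a standard Gaussian, and $\Sigma$ is independent of it and is distributed as the average of $N-1$ independent copies of $GG^T$. The expectation is therefore $2|A_j|_2^2/(N-1)$. We have $|A_1|_2\leq d|P|_2$, and Lemma \ref{hyperLem} gives $|A_2|_2=|\nabla P|_4^2\leq3^dd|P|_2^2$. Integrating over $\alpha\in[0,\pi/2]$, we obtain
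$$
|\E[\Psi(Bt)]-\E[\Psi(X)]|\leq\sqrt{\frac{2}{N-1}}\,L\left(2^L+12^L\right)\leq2^{-L}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{PRGCor}]
It suffices to achieve error $O(r\epsilon)$, since we may then rescale $\epsilon$. Let $L=\lceil Crd\log(2rd/\epsilon)\rceil$ and $N=2^{12L}$. If $n\leq N$, then $\log n=O(L)$, and by Equation \eqref{basicSeedEqn} the basic generator already has the required seed length. So suppose that $n>N$.

Use Lemma \ref{sampleLem} to generate an $n\times N$ matrix $B$ within total variation distance $\epsilon$ of a $4d$-design. This takes
$$
O(d\log(nNd/\epsilon))=O(d\log n)+\poly(r,d,\log(1/\epsilon))
$$
random bits. Independently, let $T\in\R^N$ be the output of the basic generator for functions of $3r+1$ PTFs of degree $2d$, with error $\epsilon$. This takes $\poly(r,d,\log(1/\epsilon))$ bits, because $\log N=12L$. Let $Z=BT/|T|$, with $Z=0$ if $T=0$.

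Let $f$ be a function of the signs of degree-$d$ polynomials $p_1,\ldots,p_r$, and fix $B$. Separating the terms of $p_j$ by the parity of their degree, we can write
$$
|T|^dp_j(BT/|T|)=a_j(T)+|T|b_j(T)
$$
for $T\neq0$, where $a_j$ and $b_j$ are polynomials of degrees at most $d$ and $d-1$. The sign of this quantity is determined by the signs of $a_j$, $b_j$ and $a_j^2-|T|^2b_j^2$. Together with the sign of $|T|^2$, this exhibits $f(Z)$ as a function of $3r+1$ PTFs of degree $2d$ in $T$. So replacing $T$ by a Gaussian changes $\E[f(Z)]$ by at most $\epsilon$. After this replacement, $T/|T|$ is uniform on the sphere. Lemmas \ref{projectLem} and \ref{accurateLem} now show that $Z$ $O(\epsilon)$-fools $f$.

The entries of $Z$ are at most $4\sqrt{dN}$ in absolute value, so by Lemma \ref{roundLem} we may round them to $O(d\log(nd/\epsilon))$ bits. Since $N<n$, the whole computation takes time $\poly(n,r,d,\log(1/\epsilon))$.
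\end{proof}

\end{document}
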